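\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[a4paper]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\tB}{\widetilde{\mathcal{B}}}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\supp}{s}
\DeclareMathOperator{\des}{des}
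\newcommand{\Irr}{\textup{\textbf{(Irr)}}}
\newcommand{\Atoms}{\textup{\textbf{(Atoms)}}}
\newcommand{\BST}{\textup{\textbf{(BS)}}}
\newcommand{\EXP}{\textup{\textbf{(EXP)}}}

\title[Quantum ergodicity for right-angled groups]{Quantum ergodicity for expanding Schreier graphs of right-angled Artin and Coxeter groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study finite Schreier graphs which converge locally to the standard Cayley graph of an irreducible right-angled Artin or Coxeter group that is not virtually cyclic. Assuming only that large sets of vertices expand, we prove quantum ergodicity throughout the spectrum, for every orthonormal eigenbasis and all bounded observables, and we identify the local correlations of the eigenfunctions. Nothing is assumed about the Green function of the limit. The result allows arbitrary weights on the generators and extends to many other graph products. We also show that the adjacency operator generates a maximal abelian subalgebra of the group von Neumann algebra.
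\end{abstract}

\maketitle

\section{Introduction}

Anantharaman and Le Masson \cite{ALM} showed that Shnirelman's equidistribution theorem has a counterpart on large finite graphs: on regular expanders with few short cycles, most eigenfunctions of the adjacency matrix spread evenly over the vertices. This property is called quantum ergodicity. It was extended to non-regular graphs in \cite{AS} and to quantum graphs in \cite{AISW}, under a quantitative form of absolute continuity for the limiting spectrum. In these works the Benjamini--Schramm limit is a tree, and the proofs rely on the fact that a tree is disconnected by the removal of one edge.

Less is known when the limit has many cycles. Graphs with $\Z^d$ symmetry can be treated by Floquet theory \cite{MS}. In general, expansion and absolutely continuous spectrum do not suffice \cite{McK}. Recently Bordenave, Letrouit and Sabri \cite{BLS} considered Schreier graphs converging to the Cayley graph of a group $\Gamma$, with right-angled Coxeter groups among their applications. To handle all bounded observables they make four assumptions: the rapid decay property for $\Gamma$, two-sided bounds on the spectral density, a weighted fourth moment estimate on the Green function, and \emph{strong convergence} of the finite actions. The last one asks that no element of $\C[\Gamma]$ have a nontrivial outlying eigenvalue, and is far more restrictive than expansion. This leaves open whether expansion alone implies quantum ergodicity for right-angled Coxeter groups, as it does for regular trees.

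We show that it does, for every irreducible right-angled Coxeter or Artin group which is not virtually cyclic, and with no spectral hypothesis. These groups may be one-ended, may be cocompact lattices of $\mathbb H^2$, $\mathbb H^3$ or $\mathbb H^4$, and may contain $\Z^d$ or products of free groups. If the Schreier graph has vertex set $X_N$ of size $N$ and $(\psi_j^{(N)})$ is any orthonormal eigenbasis, we prove that
\begin{equation}\label{e:intro}
\lim_{N\to\infty}\frac1N\sum_{j=1}^N\Big|\sum_{x\in X_N}f_N(x)|\psi_j^{(N)}(x)|^2-\frac1N\sum_{x\in X_N}f_N(x)\Big|^2=0
\end{equation}
for all uniformly bounded functions $f_N$. This applies in particular to congruence quotients. We do not obtain a rate of convergence, nor the small scale mixing which \cite{BLS} derive from their stronger assumptions.

Behind \eqref{e:intro} lies the fact that the adjacency operator $H$ of the infinite graph has no conserved quantities other than its own functions. In particular it generates a maximal abelian subalgebra of the group von Neumann algebra. For free groups this is a theorem of Pytlik \cite{Pyt}, and radial subalgebras of some other free products are treated in \cite{BR,CSW}. Along the way we have to show that $H$ has purely absolutely continuous spectrum. For right-angled Artin groups, a logarithmic modulus of continuity of the spectral measure was obtained in \cite{Bor}.

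The proof has four steps.
\begin{enumerate}[(1)]
\item In Section~\ref{s:red} we reduce \eqref{e:intro} to a statement about the projections $p$ which commute with $H$ in a crossed product. This is the usual time averaging argument, in the spirit of \cite{Zel}.
\item In Section~\ref{s:nb} we cut the Cayley graph along an infinite wall, which takes the place of an edge of a tree. We use the idea of non-backtracking eigenfunctions weighted by the Green function, due to \cite{A,AS,AISW}. The weights are now operators on the wall. Up to affine changes they are the subordination functions of free probability \cite{Bia,Voi}. We show that the spectral density of $p$ has the same von Neumann rank on the two sides of the wall, and that no current flows between $p$ and $1-p$. Boundary values of subordination functions were used to study invariant projections and atoms in \cite{Bel,BBL}.
\item On a tree one would now prove that a Markov chain on the directed edges mixes. A wall carries infinitely many channels, and the difficulty is to exclude that some of them decouple from the others. In Section~\ref{s:supp} we do this by comparing walls of different types. Their sides are nested, so the equality of ranks forces an equality of supports, and a support which is shared by all walls must be trivial. This is the main new step.
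\item In Section~\ref{s:sing} we show that the density of a nonzero $p$ cannot vanish. Otherwise a wave would escape through each of two disjoint cones with too high a probability.
\end{enumerate}
The steps are combined in Section~\ref{s:end}. Appendix~\ref{s:app} contains the proofs of two lemmas on boundary values.

\section{Main results}\label{s:main}

\subsection{Graph products}
Let $\cG=(V,\sim)$ be a finite simple graph, and let $(\Gamma_v)_{v\in V}$ be nontrivial finitely generated groups. The \emph{graph product} $\Gamma$ is the quotient of the free product of the $\Gamma_v$ in which $\Gamma_v$ and $\Gamma_w$ commute whenever $v\ne w$ and $v\not\sim w$. Thus edges mark the pairs which do \emph{not} commute, as in a Coxeter diagram. If all $\Gamma_v$ equal $\Z$, then $\Gamma$ is a right-angled Artin group. If they all equal $\Z/2\Z$, it is a right-angled Coxeter group.

For each $v$, fix a finite sum $a_v=\sum_{g\in\Gamma_v\setminus\{1\}}a_v(g)\,g$ with real coefficients $a_v(g)=a_v(g^{-1})$, whose support generates $\Gamma_v$. We put
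\[
H=\sum_{v\in V}a_v .
\]
Acting on $\ell^2(\Gamma)$ by left multiplication, $H$ is a weighted adjacency operator of a Cayley graph. It belongs to the group von Neumann algebra $L\Gamma$. Let $m_v<1$ be the largest mass of an atom of the spectral measure of $a_v$ at the vector $\delta_1$. We always assume the following.

\medskip
\noindent\Irr{} The graph $\cG$ is connected and has at least two vertices.

\smallskip
\noindent\Atoms{} Either $m_v+m_w<1$ for at least one edge $v\sim w$, or all $\Gamma_v$ equal $\Z/2\Z$ and $|V|\ge3$.
\medskip

If $\Gamma_v=\Z$, then $m_v=0$. So these assumptions cover all irreducible right-angled Artin and Coxeter groups except $\Z$, $\Z/2\Z$ and the infinite dihedral group. They also cover every graph product satisfying \Irr{} in which at least one vertex group is $\Z$.

\subsection{Main result}
Let $\Gamma$ act on sets $X_N$ of cardinality $N$, where $N\to\infty$ along a subsequence of the integers. Write $(\rho_N(\gamma)\psi)(x)=\psi(\gamma^{-1}x)$ and $H_N=\rho_N(H)$. Let $(\psi_j)_{j=1}^N$ be any orthonormal basis of $\ell^2(X_N)$ with $H_N\psi_j=\lambda_j\psi_j$. The Schreier graph joins $x$ to $sx$ for $s$ in the support of $H$, and $\partial S$ denotes the edge boundary of $S\subset X_N$. We make two assumptions.

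\medskip
\noindent\BST{} Each $\gamma\neq1$ fixes $o(N)$ points of $X_N$.

\smallskip
\noindent\EXP{} For each $\varepsilon>0$ there is $c>0$ such that, for large $N$, every $S\subset X_N$ with $\varepsilon N\le|S|\le(1-\varepsilon)N$ satisfies $|\partial S|\ge cN$.
\medskip

The first is Benjamini--Schramm convergence to the Cayley graph. The second holds for every family of expanders.

\begin{thm}\label{t:qe}
Assume \Irr, \Atoms, \BST{} and \EXP. Let $f_N:X_N\to\C$ satisfy $\|f_N\|_\infty\le1$, and let $\langle f_N\rangle$ be its mean. Then
\begin{equation}\label{e:qe}
\lim_{\delta\downarrow0}\limsup_{N\to\infty}\frac1N\sum_{i,j\,:\,|\lambda_i-\lambda_j|\le\delta}\big|\langle\psi_i,f_N\psi_j\rangle-\langle f_N\rangle\mathbf 1_{i=j}\big|^2=0 .
\end{equation}
In particular \eqref{e:intro} holds.
\end{thm}

We can also describe the correlations between the values of an eigenfunction at nearby points. For $\Im z>0$ and $\gamma\in\Gamma$, put
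\[
\Phi_\gamma(z)=\frac{\Im\langle\delta_\gamma,(H-z)^{-1}\delta_1\rangle}{\Im\langle\delta_1,(H-z)^{-1}\delta_1\rangle}\,.
\]

\begin{thm}\label{t:cor}
Under the same assumptions, let $\cF\subset\Gamma$ be finite and let $k_N:X_N\times\cF\to[-1,1]$. Then
\[
\lim_{\eta\downarrow0}\limsup_{N\to\infty}\frac1N\sum_{j=1}^N\bigg|\sum_{x\in X_N,\,\gamma\in\cF}k_N(x,\gamma)\Big(\Re\big[\overline{\psi_j(x)}\psi_j(\gamma^{-1}x)\big]-\frac{\Phi_\gamma(\lambda_j+\ii\eta)}{N}\Big)\bigg|^2=0 .
\]
\end{thm}

The last statement concerns the infinite graph only.

\begin{thm}\label{t:masa}
Assume \Irr{} and \Atoms. Then $H$ generates a maximal abelian subalgebra of $L\Gamma$, and its spectrum on $\ell^2(\Gamma)$ is purely absolutely continuous.
\end{thm}

\begin{rem}
Assumption \EXP{} is necessary for \eqref{e:qe}. Suppose that, along a subsequence, $S_N$ has density in $[\varepsilon,1-\varepsilon]$ and $|\partial S_N|=o(N)$. For $f_N=\mathbf 1_{S_N}$ we then have
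\[
\sum_{i,j}|\lambda_i-\lambda_j|^2|\langle\psi_i,f_N\psi_j\rangle|^2=\|[H_N,f_N]\|_{\mathrm{HS}}^2=o(N).
\]
So the pairs with $|\lambda_i-\lambda_j|\le\delta$ carry all but $o(N)$ of $\|f_N-\langle f_N\rangle\|^2_{\mathrm{HS}}\ge\varepsilon(1-\varepsilon)N$.

If $\cG$ is disconnected, the sum of the $a_v$ over one component is a further conserved quantity. Some condition on the atoms is needed for Theorem~\ref{t:masa}, since for $V=\{v,w\}$ the operator $H$ has an eigenvalue as soon as $m_v+m_w>1$ \cite{BV}. We do not treat the graph products for which \Atoms{} fails.
\end{rem}

\subsection{Examples}
\subsubsection{Coxeter groups}
Let $\Gamma$ be an irreducible right-angled Coxeter group with $|V|\geq3$. An example is the group generated by the reflections in the faces of a right-angled dodecahedron in $\mathbb H^3$. The Tits representation embeds $\Gamma$ in $\mathrm{GL}_{|V|}(\Z)$. Let $X_N$ run through its images modulo large primes. Then \BST{} is clear. The Zariski closure of $\Gamma$ is computed in \cite{BH} and has a perfect identity component, so these Cayley graphs are expanders by \cite{SGV}. See \cite{CLST} for this argument. Theorems~\ref{t:qe} and~\ref{t:cor} therefore apply.

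\subsubsection{Artin groups}
The right-angled Artin group of $\cG$ has finite index in the right-angled Coxeter group of the graph obtained by attaching a leaf to each vertex of $\cG$ \cite{DJ}. Under \Irr, its congruence quotients satisfy \BST{} and \EXP{} for the same reasons.

\section{Preliminary constructions and notation}\label{s:prelim}

\subsection{Walls and cones}\label{ss:walls}
We use the normal form theorem for graph products \cite{Gr}. For $J\subset V$, let $\Gamma_J$ be the subgroup generated by the $\Gamma_w$, $w\in J$. Then $\Gamma_J\cap\Gamma_{J'}=\Gamma_{J\cap J'}$. Put $\lk(v)=\{w\ne v:w\not\sim v\}$ and $\st(v)=\lk(v)\cup\{v\}$. Once a vertex $v$ is fixed, we write
\[
J_0=\lk(v),\qquad J_1=\st(v),\qquad J_2=V\setminus\{v\},\qquad\Lambda=\Gamma_{J_0}.
\]
We have $\Gamma_{J_1}=\Gamma_v\times\Lambda$ and $\Gamma=\Gamma_{J_1}*_\Lambda\Gamma_{J_2}$. Each element outside $\Lambda$ is a product of factors taken alternately from $\Gamma_{J_1}\setminus\Lambda$ and $\Gamma_{J_2}\setminus\Lambda$. Let $C_i$ be the set of elements whose first factor lies in $\Gamma_{J_i}$, so that $\Gamma=\Lambda\sqcup C_1\sqcup C_2$. When the indices $i,j$ refer to the two sides, we always have $\{i,j\}=\{1,2\}$. The normal forms give the following facts.
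\begin{enumerate}[(C1)]
\item $\Lambda C_i=C_i$ and $C_j\cap\Gamma_{J_i}=\emptyset$. If $g\in\Gamma_{J_i}\setminus\Lambda$, then $g(\Gamma\setminus C_i)\subset C_i$.
\item Let $s\in\Gamma_w\setminus\{1\}$. Then $C_is\subset C_i\cup\Lambda$. The coset $\Lambda s$ is contained in $\Lambda$, $C_1$ or $C_2$ according as $w\in\lk(v)$, $w=v$ or $w\sim v$.
\item The cone $C(v):=C_1$ consists of the elements having a reduced expression which starts with a letter of $\Gamma_v$. Hence $C(v)\cap C(w)=\emptyset$ if $v\sim w$. Multiplication is a bijection $\Gamma_v\times(\Gamma\setminus C(v))\to\Gamma$.
\end{enumerate}
By (C2), the \emph{wall} $\Lambda$ separates $C_1$ from $C_2$ in the right Cayley graph. We split $H$ accordingly:
\[
H=b_0+b_1+b_2,\qquad b_0=\sum_{w\in\lk(v)}a_w,\qquad b_1=a_v,\qquad b_2=\sum_{w\sim v}a_w .
\]

\subsection{Operators}
Let $\Gamma$ act on a standard probability space $(X,\mathbb P)$, preserving $\mathbb P$. The action need not be free, and $X$ may be a point. Let $M=L^\infty(X)\rtimes\Gamma\supset L\Gamma$, with its trace $\tau$. Elements of $L^2(M)$ are series $\xi=\sum_\gamma\gamma f_\gamma$ with $f_\gamma\in L^2(X)$. We call $\xi$ \emph{real} if all $f_\gamma$ are real, that is, if $\xi$ is fixed by the antilinear $*$-automorphism which conjugates the coefficients. For $C\subset\Gamma$ we put $P_C\xi=\sum_{\gamma\in C}\gamma f_\gamma$, and we say that $\xi$ \emph{lives on} $C$ if $P_C\xi=\xi$.

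It is convenient to treat the energy as an additional variable. Fix a bounded open interval $I$ containing the spectrum of $H$, and let
\[
\cM=L^\infty(I\times X)\rtimes\Gamma,\qquad\cM_J=L^\infty(I\times X)\rtimes\Gamma_J,\qquad\hat\tau=\int_I\tau\,\dd\lambda ,
\]
where $\Gamma$ acts trivially on $I$. The notation above extends to $\cM$. The conditional expectation onto $\cM_J$ is $E_J=P_{\Gamma_J}$, and $\cM_J\cap\cM_{J'}=\cM_{J\cap J'}$. With $v$ fixed we write $E_k=E_{J_k}$, $P_i=P_{C_i}$ and $\cB=\cM_{J_0}$. By (C1), $P_i$ commutes with left multiplication by $\cB$.

For each $\eta>0$, a holomorphic $M$-valued function of $z=\lambda+\ii\eta$ defines an element of $\cM$. The main example is the Green function $G=(H-z)^{-1}$. If $G^\sharp$ denotes $G$ or $G^*$, the spectral theorem gives
\begin{equation}\label{e:ward}
\|\sqrt\eta\,G^\sharp x\|_{L^2(\cM)}^2\le\pi\|x\|_{L^2(M)}^2,\qquad x\in M .
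\end{equation}

\subsection{Boundary values}
A tilde denotes the algebra of operators affiliated with a finite von Neumann algebra. It is a complete topological $*$-algebra for convergence in measure \cite{Nel,FK}. Convergence in $L^1$ implies convergence in measure, and the converse holds for families bounded in $L^2$. \emph{Unless stated otherwise, limits of operators are taken in measure as $\eta\downarrow0$.} For a positive affiliated operator $x$, let $\supp(x)$ be its support projection and $\rk x=\hat\tau(\supp(x))$ its rank. If $a$ is invertible in $\widetilde\cM$, then $\rk(axa^*)=\rk x$. The same holds for matrices over $\widetilde\cM$.

The next two lemmas are proved in Appendix~\ref{s:app}.

\begin{lem}\label{l:bv}
Let $A(z)\in M$ be holomorphic for $\Im z>0$, with $\Im A(z)\ge0$. Then $A$ has a limit in $\widetilde\cM$. If $\Im A(z)$ is invertible for every $z$, the limit is invertible in $\widetilde\cM$.
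\end{lem}

\begin{lem}\label{l:fatou}
Let $x_\eta\in\cM$ be positive, with $x_\eta\to x$ and $E_J(x_\eta)\to y$. Then $\supp(x)\le\supp(y)$.
\end{lem}

Applying Lemma~\ref{l:bv} to $E_J(xGx^*)$ and polarizing, we see that
\begin{equation}\label{e:conv}
E_J(xG^\sharp x')\ \text{ converges, for all }x,x'\in M\text{ and }J\subset V .
\end{equation}
In particular such a quantity tends to zero after multiplication by $\eta$.

With $v$ fixed, call a family \emph{admissible} if it is a finite sum of terms $\beta_\eta xG^\sharp x'$, where $x,x'\in M$ and $\beta_\eta\in\cB$ converges. The next lemma says that, at large distances, a fixed operator does not move anything across the wall. It rests on the same finiteness property as the Fredholm module of a tree \cite{JV}.

\begin{lem}\label{l:cut}
Let $\xi,\zeta$ be admissible, $T\in M$ and $J\supset J_0$. Then
\[
\eta\,E_J\big([P_i(\xi T)-P_i(\xi)T]\,\zeta^*\big)\longrightarrow0 .
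\]
\end{lem}

\begin{proof}
The factors $\beta_\eta$ can be taken outside, so we may assume that they equal $1$. By \eqref{e:ward} and Cauchy--Schwarz, the $L^1$ norm of the expression is then at most a constant times $\|T\|_2$, uniformly in $\eta$. It is therefore enough to treat $T=\gamma f$ with $f\in L^\infty(X)$. In this case the bracket equals $(P_{C_i\gamma^{-1}}-P_{C_i})(\xi)\,T$.

Write $\gamma$ as a word in the vertex groups, with prefixes $\gamma_0=1,\dots,\gamma_n=\gamma$. By (C1) and (C2), the symmetric difference of $C_i\gamma^{-1}$ and $C_i$ is a union of some of the cosets $\Lambda\gamma_k^{-1}$. So the expression is $\eta$ times a finite sum of terms $\pm E_0(\xi\gamma_k)E_J(\gamma_k^{-1}T\zeta^*)$. These converge by \eqref{e:conv}.
\end{proof}

\section{Reduction to conserved projections}\label{s:red}

We call a projection $p\in M$ \emph{conserved} if it commutes with $H$. The rest of the paper is devoted to the following statement.

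\begin{thm}\label{t:comm}
Assume \Irr{} and \Atoms, and let the action on $X$ be ergodic. Every conserved projection which is real, or which belongs to $L\Gamma$, is a spectral projection of $H$. Moreover $\mathbf 1_\Delta(H)=0$ for every Borel set $\Delta$ of Lebesgue measure zero.
\end{thm}

A von Neumann algebra is generated by its projections, so Theorem~\ref{t:masa} follows by taking $X$ to be a point.

\begin{proof}[Proof of Theorems~\ref{t:qe} and~\ref{t:cor}, assuming Theorem~\ref{t:comm}]
Let $k_N$ be as in Theorem~\ref{t:cor}, and let $T_N$ be the self-adjoint part of $\sum_{\gamma\in\cF}k_N(\cdot,\gamma)\rho_N(\gamma)$. For Theorem~\ref{t:qe} we may assume that $f_N$ is real, and this is the case $\cF=\{1\}$.

\smallskip
\textbf{Step 1: The limiting system.}
Let $X=([-1,1]^{\cF})^\Gamma$ with the shift action. The map $\iota_N(x)=(k_N(\gamma^{-1}x,\cdot))_{\gamma\in\Gamma}$ from $X_N$ to $X$ is equivariant. Any subsequence has a further subsequence along which the images of the uniform measures converge weakly to an invariant measure $\mathbb P$. We work along such a subsequence.

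The measure $\mathbb P$ is ergodic. Indeed, let $S$ be invariant with $0<\mathbb P(S)<1$, and choose a continuous $\chi:X\to[0,1]$ with $\|\chi-\mathbf 1_S\|_1<\varepsilon$. Then $\int\min(\chi,1-\chi)\,\dd\mathbb P<\varepsilon$, and $\|\chi\circ s-\chi\|_1<2\varepsilon$ for all $s\in\Gamma$. For large $N$ the set $S_N=\{\chi\circ\iota_N>1/2\}$ therefore has density within $3\varepsilon$ of $\mathbb P(S)$, and $|sS_N\triangle S_N|\le5\varepsilon N$ for every generator $s$. For small $\varepsilon$ this contradicts \EXP.

\smallskip
\textbf{Step 2: Time averages.}
Let $k_\gamma\in C(X)$ be the coordinate for which $k_\gamma\circ\iota_N=k_N(\cdot,\gamma)$. Let $T\in M$ be the self-adjoint part of $\sum_\gamma k_\gamma\gamma$, and put
\[
T^{(t)}=\frac1{2t}\int_{-t}^t\ee^{\ii uH}T\ee^{-\ii uH}\,\dd u .
\]
By \BST, the normalized trace of any polynomial in $(H_N,T_N)$ converges to the trace of the same polynomial in $(H,T)$. By polynomial approximation, for each continuous $\varphi$ and $t>0$,
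\begin{equation}\label{e:hs}
\frac1N\sum_{i,j}\Big(\frac{\sin t(\lambda_i-\lambda_j)}{t(\lambda_i-\lambda_j)}\Big)^2\big|\langle\psi_i,T_N\psi_j\rangle-\varphi(\lambda_j)\mathbf 1_{i=j}\big|^2\longrightarrow\|T^{(t)}-\varphi(H)\|_2^2 .
\end{equation}

By the mean ergodic theorem, $T^{(t)}$ converges in $L^2$, as $t\to\infty$, to the conditional expectation $T^{(\infty)}$ of $T$ onto the commutant of $H$ in $M$. This operator is real and self-adjoint, so its spectral projections are real and conserved. By Theorem~\ref{t:comm} it is a function of $H$. Hence it is the orthogonal projection of $T$ onto the functions of $H$.

To compute it, let $\mu_\gamma(\Delta)=\langle\delta_\gamma,\mathbf 1_\Delta(H)\delta_1\rangle$ and $\mu=\mu_1$. These measures are real, with $\mu_\gamma=\mu_{\gamma^{-1}}$ and $|\mu_\gamma|\le\mu$. Put $\phi_\gamma=\dd\mu_\gamma/\dd\mu$ and $\bar k_\gamma=\int k_\gamma\,\dd\mathbb P$. Since $\tau(k_\gamma\gamma\varphi(H))=\bar k_\gamma\int\varphi\,\dd\mu_\gamma$, we get
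\[
T^{(\infty)}=\sum_{\gamma\in\cF}\bar k_\gamma\,\phi_\gamma(H).
\]

\smallskip
\textbf{Step 3: Conclusion.}
Fix $\eta>0$ and start from a subsequence realizing the upper limit in Theorem~\ref{t:cor}. Apply \eqref{e:hs} with $\varphi=\sum_\gamma\bar k_\gamma\Phi_\gamma(\cdot+\ii\eta)$, keep the terms $i=j$ and let $t\to\infty$. As the mean of $k_N(\cdot,\gamma)$ tends to $\bar k_\gamma$, the upper limit is at most
\[
\Big(\sum_{\gamma\in\cF}\|\phi_\gamma-\Phi_\gamma(\cdot+\ii\eta)\|_{L^2(\mu)}\Big)^2 .
\]
Now $\Phi_\gamma$ is the quotient of the Poisson integrals of $\mu_\gamma$ and $\mu$. It is bounded by $1$ and tends to $\phi_\gamma$ at $\mu$-almost every point. This proves Theorem~\ref{t:cor}.

If \eqref{e:qe} fails, the average in it stays above some $\varepsilon>0$ along a subsequence on which $\delta=\delta_N\to0$. Then \eqref{e:hs} with $\varphi=\bar k_1$ gives $\varepsilon\le\|T^{(t)}-\bar k_1\|_2^2$ for all $t$. This contradicts $T^{(\infty)}=\bar k_1$.
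\end{proof}

\section{Non-backtracking operators across a wall}\label{s:nb}

In this section a vertex $v$ is fixed.

\subsection{Construction}
On a tree, the non-backtracking eigenfunction of \cite{A,AS,AISW} combines the values of an eigenfunction at the two ends of an edge. Its coefficient is chosen so that the same combination of Green functions vanishes on one side of the edge. The operators $Z_i$ below have this property with respect to the wall.

\begin{lem}\label{l:nb}
There are holomorphic functions $\Sigma_1(z),\Sigma_2(z)\in L\Lambda$ on the upper half-plane, with positive invertible imaginary parts, such that $Z_iG$ lives on $C_i$, where $Z_i=b_i+\Sigma_i$.
\end{lem}

\begin{proof}
Let $R_i$ be the compression to $\ell^2(C_i)$ of right multiplication by $H$. Define $A_i:\ell^2(\Lambda)\to\ell^2(C_i)$ by $A_ix=xb_i$. The operator $A_i^*(R_i-z)^{-1}A_i$ commutes with left translations by $\Lambda$, so it is right multiplication by some $\Sigma_i(z)\in L\Lambda$. Since $b_i^2$ lives on a subgroup which meets $\Lambda$ trivially, $A_i^*A_i=\tau(b_i^2)$, and this is positive by \Irr. Hence $\Im\Sigma_i$ is positive and invertible.

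Let $\Xi_i=(R_i-z)^{-1}b_i\in\ell^2(C_i)$. By (C2), $\Xi_i(H-z)=b_i+A_i^*\Xi_i=b_i+\Sigma_i$. Thus $Z_iG=\Xi_i$.
\end{proof}

We also introduce
\begin{equation}\label{e:W}
W_i=Z_j-(H-z)=z-b_0+\Sigma_j-b_i,\qquad D=Z_i+W_i=z-b_0+\Sigma_1+\Sigma_2 .
\end{equation}
Both $Z_i$ and $W_i$ belong to $\cM_{J_i}$, while $D\in\cB$. On solutions of $(H-z)\psi=0$, the operator $W_i$ acts as $Z_j$. Since $W_iG=Z_jG-1$, (C1) gives
\begin{equation}\label{e:sub}
P_i(W_iG)=0,\qquad E_i(G)=-W_i^{-1},\qquad W_iE_i(\Im G)W_i^*=\Im W_i\in\cB .
\end{equation}
By Lemma~\ref{l:bv}, the operators $\Sigma_i,Z_i,W_i,D$ have invertible limits. We denote the limits by the same letters.

\subsection{Spectral densities of a conserved projection}
Let $p$ be conserved, and put
\[
F=F^p=p\Im G=\eta\,GpG^* .
\]
By \eqref{e:conv}, we may define the positive operators
\[
Y_J=\lim E_J(F),\qquad Y_i=Y_{J_i},\qquad y_i=\lim E_0(Z_iFZ_i^*)\in\tB .
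\]
We have $(H-z)F=\eta pG^*$. By \eqref{e:conv}, the limit of $E_0(Z_kFZ_l^*)$ is therefore unchanged if either factor $Z_j$ is replaced by the corresponding $W_i$. In particular,
\begin{equation}\label{e:yeta}
y_{j,\eta}:=E_0(W_iFW_i^*)\longrightarrow y_j,\qquad 0\le y_{j,\eta}\le\Im W_i .
\end{equation}
The inequality comes from \eqref{e:sub}, and is an equality when $p=1$.

\begin{prp}\label{p:rank}
Let $p$ be conserved.
\begin{enumerate}[\rm(i)]
\item $W_iY_iW_i^*=y_j$, and $E_0(Z_1FZ_2^*)\to0$.
\item The operators $Y_1,Y_2,y_1,y_2$ have the same rank, and $\supp(Z_iY_iZ_i^*)=\supp(y_i)$.
\item For $\alpha,\beta\in\tB$, we have $(\alpha Z_i+\beta W_i)Y_i=0$ if and only if $\alpha y_i=\beta y_j=0$.
\end{enumerate}
\end{prp}

\begin{proof}
(i) The family $\xi=W_iG$ is admissible and $P_i\xi=0$. If $\theta\in L^2(\cM)$ also satisfies $P_i\theta=0$, then by (C1) all coefficients of $\theta\xi^*$ on $\Gamma_{J_i}\setminus\Lambda$ vanish, so $E_i(\theta\xi^*)=E_0(\theta\xi^*)$. Taking $\theta=(1-P_i)(\xi p)$, we get
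\[
W_iE_i(F)W_i^*-y_{j,\eta}=\eta\,(E_i-E_0)(\xi p\xi^*)=\eta\,(E_i-E_0)\big(P_i(\xi p)\xi^*\big).
\]
This tends to zero by Lemma~\ref{l:cut}.

Next let $\xi=Z_1G=P_1\xi$ and $\zeta=Z_2G=P_2\zeta$. By Lemma~\ref{l:cut}, $E_0(Z_1FZ_2^*)=\eta E_0(P_1(\xi)p\zeta^*)$ has the same limit as $\eta E_0(P_1(\xi p)\zeta^*)$. The latter is zero, because $C_1$ and $C_2$ are disjoint and invariant under $\Lambda$.

(ii) By (i), $\rk Y_i=\rk y_j$. Lemma~\ref{l:fatou}, applied to $Z_iE_i(F)Z_i^*$, gives $\supp(Z_iY_iZ_i^*)\le\supp(y_i)$. Hence $\rk Y_i\le\rk y_i=\rk Y_j$. Exchanging $i$ and $j$, we obtain equality throughout.

(iii) If $\alpha y_i=\beta y_j=0$, then $\alpha Z_iY_i=0$ by (ii) and $\beta W_iY_i=0$ by (i).

For the converse we would like to apply $E_0$, but we must first make the operators integrable. For $\eta>0$, put
\[
K_\eta=Z_iW_i^{-1},\qquad t_\eta=y_{j,\eta}(1+y_{j,\eta})^{-1},\qquad\kappa_\eta=\big(1+E_0(Z_i(\Im G)Z_i^*)\big)^{-1}.
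\]
These converge to limits $K,t,\kappa$, where $t=y_j(1+y_j)^{-1}$ and $\kappa$ is invertible in $\tB$. By \eqref{e:sub}, $K_\eta=-E_i(Z_iG)$, so $E_0(K_\eta)=0$. Also $t_\eta^2\le y_{j,\eta}\le\Im W_i$, whence
\[
K_\eta t_\eta^2K_\eta^*\le Z_iE_i(\Im G)Z_i^* .
\]
It follows that $\|\kappa_\eta K_\eta t_\eta\|_2^2\le|I|$. So $\kappa_\eta K_\eta t_\eta$ converges in $L^1$ to $u=\kappa Kt$, and $E_0(u)=0$.

Suppose now that $(\alpha Z_i+\beta W_i)Y_i=0$. Multiplying on the right by $W_i^*(1+y_j)^{-1}$ gives $\alpha'u+\beta t=0$, where $\alpha'=\alpha\kappa^{-1}$. Multiply on the left by $(1+\alpha'\alpha'^*+\beta\beta^*)^{-1}$, which makes both coefficients bounded, and apply $E_0$. We find $\beta t=0$, that is, $\beta y_j=0$. Then $\alpha Z_iY_i=0$, and $\alpha y_i=0$ by (ii).
\end{proof}

\subsection{Currents}
Let $h=b_1+d$, where $d\in L\Lambda$ is self-adjoint and will be chosen in Section~\ref{s:supp}. The pair $(\psi,h\psi)$, restricted to the wall, plays the role of the Cauchy data of an eigenfunction $\psi$. The density of these data, and the matrix of the Wronskian, are
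\[
Q^p=\lim\begin{pmatrix}E_0(F)&E_0(Fh)\\E_0(hF)&E_0(hFh)\end{pmatrix}\in M_2(\tB),\qquad\sigma=\begin{pmatrix}0&1\\-1&0\end{pmatrix}.
\]

\begin{prp}\label{p:flux}
If $p,q$ are conserved and $pq=0$, then $Q^p\sigma Q^q=0$.
\end{prp}

\begin{proof}
For $\xi\in\cM$, (C2) gives Green's formula
\[
P_1(\xi(H-\lambda))-P_1(\xi)(H-\lambda)=E_0(\xi)b_1-E_0(\xi b_1)=E_0(\xi)h-E_0(\xi h).
\]
Let $x,x'\in\{1,h\}$. Take $\xi=xF^p$, multiply on the right by $F^qx'$ and apply $E_0$. The right-hand side becomes
\[
E_0(xF^p)E_0(hF^qx')-E_0(xF^ph)E_0(F^qx'),
\]
and the limits of these four expressions are the entries of $Q^p\sigma Q^q$. Since $(H-\lambda)\Im G=\eta\Re G$, the left-hand side becomes a linear combination of terms $\eta E_0\big(P_1(xG^\sharp p)\,qG^\flat x'\big)$ with $G^\sharp,G^\flat\in\{G,G^*\}$. By Lemma~\ref{l:cut}, each has the same limit as $\eta E_0\big(P_1(xG^\sharp)pqG^\flat x'\big)=0$.
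\end{proof}

\section{Supports of the spectral densities}\label{s:supp}

\subsection{Comparing different walls}
Let $p$ be conserved. For each $v\in V$, put
\[
e_v=\supp(Y_{\st(v)})\in\cM_{\st(v)},\qquad f_v=\supp(Y_{V\setminus\{v\}})\in\cM_{V\setminus\{v\}} .
\]

\begin{lem}\label{l:nest}
If $v\sim w$, then $e_v=f_w$. The number $r(p)=\hat\tau(e_v)=\hat\tau(f_v)$ does not depend on $v$.
\end{lem}

\begin{proof}
We have $\hat\tau(e_v)=\hat\tau(f_v)$ by Proposition~\ref{p:rank}(ii). If $v\sim w$, then $\st(v)\subset V\setminus\{w\}$. Lemma~\ref{l:fatou}, applied to $E_{V\setminus\{w\}}(F)$, gives $f_w\le e_v$. Likewise $f_v\le e_w$. Therefore
\[
\hat\tau(f_w)\le\hat\tau(e_v)=\hat\tau(f_v)\le\hat\tau(e_w)=\hat\tau(f_w).
\]
All these traces are equal, so $f_w=e_v$. The last claim follows from \Irr.
\end{proof}

We now fix $v$ and choose a partition $V=V'\sqcup V''$. If $\cG$ is bipartite, $V'$ is the class of $v$. Otherwise $V'=\{v\}$. In both cases $v\in V'\subset\st(v)$, and
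\begin{equation}\label{e:classes}
e_v\in\cM_{V'},\qquad f_v\in\cM_{V''} .
\end{equation}
Indeed, by Lemma~\ref{l:nest}, $e_v=f_w\in\cM_{V\setminus\{w\}}$ whenever a walk of odd length joins $v$ to $w$. Similarly $f_v=f_w$ whenever there is such a walk of even length. In the bipartite case this gives \eqref{e:classes}. In the other case it gives $e_v,f_v\in\cM_\emptyset$.

From now on we take
\[
h=\sum_{w\in V'}a_w\in\cM_{V'},\qquad h'=h-(H-\lambda)=\lambda-\sum_{w\in V''}a_w\in\cM_{V''},
\]
and we let $L=\supp(Q^p)\in M_2(\cB)$. The choice of $h$ does not depend on $p$.

\begin{prp}\label{p:L}
The entries of $L$ belong to $\cM_\emptyset=L^\infty(I\times X)$, and $(\hat\tau\otimes\operatorname{Tr})(L)=2r(p)$. For any $\rho_0,\rho_1\in\tB$,
\begin{equation}\label{e:ann}
(\rho_0,\rho_1)L=0\iff(\rho_0+\rho_1h)e_v=0\iff(\rho_0+\rho_1h')f_v=0 .
\end{equation}
\end{prp}

\begin{proof}
Recall that $h=b_1+d$. The matrix
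\[
\Theta=\begin{pmatrix}\Sigma_1-d&1\\ \lambda-b_0+\Sigma_2+d&-1\end{pmatrix}\in M_2(\tB)
\]
is invertible, because the sum of its rows is $(D,0)$. By \eqref{e:W},
\[
\Theta\binom1h=\binom{Z_1}{W_1},\qquad\Theta\binom1{h'}=\binom{W_2}{Z_2}.
\]
The first identity also holds for $\eta>0$, with $z$ in place of $\lambda$. Proposition~\ref{p:rank}(i) therefore gives
\begin{equation}\label{e:diag}
\Theta Q^p\Theta^*=\begin{pmatrix}y_1&0\\0&y_2\end{pmatrix}.
\end{equation}
This determines the trace of $L$. Write $(\rho_0,\rho_1)=(\alpha,\beta)\Theta$. By \eqref{e:diag} and Proposition~\ref{p:rank}(iii), each condition in \eqref{e:ann} is equivalent to $\alpha y_1=\beta y_2=0$.

Since $E_0$ is faithful, \eqref{e:ann} shows that $L$ is the support of each of the two matrices
\[
E_0\Big[\binom1he_v\,(1,\ h)\Big],\qquad E_0\Big[\binom1{h'}f_v\,(1,\ h')\Big].
\]
By \eqref{e:classes}, the first has entries in $\cM_{V'\cap J_0}$ and the second has entries in $\cM_{V''\cap J_0}$. The intersection of these algebras is $\cM_\emptyset$.
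\end{proof}

\subsection{The support is all or nothing}
By Proposition~\ref{p:L}, $L$ is a measurable field of projections $L(\lambda,x)$ of $\C^2$. It remains to exclude that they have rank one, and that they depend on $x$.

\begin{prp}\label{p:full}
Let the action on $X$ be ergodic, and let $p$ be a conserved projection which is real or belongs to $L\Gamma$. There is a Borel set $\Omega_p\subset I$ such that $L=\mathbf 1_{\Omega_p}(\lambda)\,\mathrm{Id}$ and $e_v=\mathbf 1_{\Omega_p}(\lambda)$. In particular $r(p)=|\Omega_p|$.
\end{prp}

\begin{proof}
\textbf{Step 1: Rank one is impossible if $p\in L\Gamma$.}
In this case nothing depends on $x$, and \eqref{e:ann} holds for almost every $\lambda$ separately. Suppose that $L(\lambda)$ has rank one. Then $e_v(\lambda)$ and $f_v(\lambda)$ are nonzero, and there is a nonzero $(\rho_0,\rho_1)\in\C^2$ with
\[
(\rho_0+\rho_1h)e_v(\lambda)=0,\qquad(\rho_0+\rho_1h')f_v(\lambda)=0 .
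\]
So $\rho_1\neq0$, the number $t=-\rho_0/\rho_1$ is an eigenvalue of $h$, and $\lambda-t$ is an eigenvalue of $H-h$. This confines $\lambda$ to a countable set.

In particular, for $p=1$ we have $L=\mathbf 1_{\Omega}(\lambda)\,\mathrm{Id}$ for some $\Omega\subset I$. For this projection $y_j=\Im\Sigma_j$ by \eqref{e:yeta}, so \eqref{e:diag} gives
\begin{equation}\label{e:imsigma}
\supp(\Im\Sigma_1)=\supp(\Im\Sigma_2)=\mathbf 1_\Omega(\lambda).
\end{equation}
For general $p$ we have $Q^p\le Q^1$, hence $L\le\mathbf 1_\Omega(\lambda)\,\mathrm{Id}$.

\smallskip
\textbf{Step 2: Rank one is impossible if $p$ is real.}
Now $F$, $Q^p$ and $L$ are real. Let $\ell(\lambda,x)\in\R^2$ be a measurable unit vector spanning the range of $L$ where $L$ has rank one, and zero elsewhere. On columns in $\tB^2$, consider the Hermitian form $[m,n]=\frac1{2\ii}m^*\sigma n$. Since $\ell$ is real, $\ell^*\sigma L=0$. Thus $[\ell,n]=0$ for all $n$ in $L\tB^2=Q^p\tB^2$.

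By \eqref{e:diag}, we can write $\ell=\ell'+\ell''$ with $\ell',\ell''\in L\tB^2$, where the second entry of $\Theta\ell'$ and the first entry of $\Theta\ell''$ vanish. Explicitly,
\[
\ell'=\binom{\psi'}{(\lambda-b_0+\Sigma_2+d)\psi'},\qquad\ell''=\binom{\psi''}{(d-\Sigma_1)\psi''}
\]
for some $\psi',\psi''\in\mathbf 1_\Omega\tB$. These two columns carry currents of opposite signs:
\[
[\ell',\ell']=\psi'^*(\Im\Sigma_2)\psi'\ge0,\qquad[\ell'',\ell'']=-\psi''^*(\Im\Sigma_1)\psi''\le0 .
\]
On the other hand, $[\ell,\ell']=[\ell,\ell'']=0$ gives
\[
[\ell'',\ell'']=-[\ell',\ell'']=-[\ell'',\ell']^*=[\ell',\ell'].
\]
So both currents vanish. By \eqref{e:imsigma}, $\psi'=\psi''=0$, and hence $\ell=0$.

\smallskip
\textbf{Step 3: Invariance.}
In both cases $L=\mathbf 1_S\,\mathrm{Id}$ for some $S\subset I\times X$, and $\hat\tau(\mathbf 1_S)=r(p)$. By \eqref{e:ann}, $1-\mathbf 1_S$ annihilates $e_v$, $he_v$, $f_v$ and $h'f_v$ from the left. Comparing traces, we get $e_v=f_v=\mathbf 1_S$. As $h-h'=H-\lambda$, it follows that $(1-\mathbf 1_S)H\mathbf 1_S=0$. Taking coefficients, we see that $S$ is invariant under the support of $H$, which generates $\Gamma$. By ergodicity, $S=\Omega_p\times X$ up to a null set.
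\end{proof}

\section{Projections with vanishing density}\label{s:sing}

Mass can be lost in a limit in measure, so it is not yet clear that $r(p)>0$ when $p\neq0$. This is the only place where \Atoms{} is used. For a conserved $p$, put $\xi_\eta=\sqrt\eta\,Gp\in L^2(\cM)$. Then $\xi_\eta\xi_\eta^*=F$, and
\begin{equation}\label{e:xi}
\|\xi_\eta\|_2^2\longrightarrow\pi\tau(p),\qquad\|(H-\lambda)\xi_\eta\|_2=\|\sqrt\eta\,p+\ii\eta\xi_\eta\|_2\longrightarrow0 .
\end{equation}

\begin{lem}\label{l:escape}
If $r(p)=0$, then for every $v\in V$,
\[
\limsup_{\eta\downarrow0}\|P_{\Gamma\setminus C(v)}\xi_\eta\|_2^2\le m_v\,\pi\tau(p).
\]
\end{lem}

\begin{proof}
Use the wall of $v$ and write $W_1=\omega-a_v$, where $\omega=z-b_0+\Sigma_2\in L^\infty(I)\,\bar\otimes\,L\Lambda$ commutes with $a_v$. By \eqref{e:yeta}, the operators $(\omega+\ii)^{-1}y_{2,\eta}(\omega^*-\ii)^{-1}$ lie between $0$ and $1$. They tend to zero in measure, since $\rk y_2=r(p)=0$. So their traces tend to zero, which means that
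\[
\|(\omega+\ii)^{-1}(\omega-a_v)\xi_\eta\|_2\longrightarrow0 .
\]
Introduce the contraction $U=(\omega-\ii)(\omega+\ii)^{-1}$ and the unitary $u=(a_v-\ii)(a_v+\ii)^{-1}$. Then $U-u=2\ii(a_v+\ii)^{-1}(\omega+\ii)^{-1}(\omega-a_v)$, so $\|(u^*U-1)\xi_\eta\|_2\to0$. For each fixed $n$ we deduce that
\begin{equation}\label{e:avg}
\|\xi_\eta-g_n(u^*U)\xi_\eta\|_2\longrightarrow0,\qquad\text{where }g_n(t)=\frac1n\sum_{k=0}^{n-1}t^k .
\end{equation}

By (C3), $L^2(\cM)=\ell^2(\Gamma_v)\otimes\mathcal K$ with $\mathcal K=\ell^2(\Gamma\setminus C(v))\otimes L^2(I\times X)$. Left multiplication by $u$ acts on the first factor, and left multiplication by $U$ acts on the second. The projection $\Pi=P_{\Gamma\setminus C(v)}$ has range $\delta_1\otimes\mathcal K$. Replacing $U$ by a unitary dilation on a larger space than $\mathcal K$ can only increase the norm of $\Pi g_n(u^*U)$. The spectral theorem for the dilation then gives
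\[
\|\Pi g_n(u^*U)\|^2\le\sup_{|s|=1}\int|g_n(\bar ts)|^2\,\dd\nu(t),
\]
where $\nu$ is the spectral measure of $u$ at $\delta_1$. This bound does not depend on $\eta$.

On the circle $|g_n|\le1$, and $g_n\to0$ uniformly outside any neighbourhood of $1$. The largest $\nu$-measure of an arc of length $\varepsilon$ tends to $m_v$ as $\varepsilon\to0$. So the upper limit of the bound as $n\to\infty$ is at most $m_v$. We conclude by \eqref{e:xi} and \eqref{e:avg}.
\end{proof}

\begin{prp}\label{p:sing}
Assume \Atoms. If $p$ is conserved and $r(p)=0$, then $p=0$.
\end{prp}

\begin{proof}
Let $v\sim w$. The cones $C(v)$ and $C(w)$ are disjoint, so
\[
\|\xi_\eta\|_2^2+\|P_{\Gamma\setminus(C(v)\cup C(w))}\xi_\eta\|_2^2=\|P_{\Gamma\setminus C(v)}\xi_\eta\|_2^2+\|P_{\Gamma\setminus C(w)}\xi_\eta\|_2^2 .
\]
By Lemma~\ref{l:escape},
\begin{equation}\label{e:two}
\limsup_{\eta\downarrow0}\|P_{\Gamma\setminus(C(v)\cup C(w))}\xi_\eta\|_2^2\le(m_v+m_w-1)\,\pi\tau(p).
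\end{equation}
If $m_v+m_w<1$ for some edge, this forces $p=0$.

There remains the Coxeter case, where $a_v=\alpha_vs_v$ with $s_v^2=1$ and $m_v=1/2$ for all $v$. Let $\des(\gamma)=\{v:\gamma\in C(v)\}$, and let $\cD$ be the set of $\gamma$ for which $\des(\gamma)$ meets every edge of $\cG$. By \eqref{e:two},
\begin{equation}\label{e:D}
\|P_{\Gamma\setminus\cD}\,\xi_\eta\|_2\longrightarrow0 .
\end{equation}
The set $\des(\gamma)$ contains no edge. So if $\cG$ is not bipartite, $\cD$ is empty and $p=0$. If $\cG$ is bipartite, $\des(\gamma)$ is one of its two classes for each $\gamma\in\cD$.

Suppose that $\gamma$ and $s_v\gamma$ both lie in $\cD$. Exactly one of them is in $C(v)$, so $\des(\gamma)$ and $\des(s_v\gamma)$ are complementary. But they agree on $\lk(v)$, by (C1) for the walls of the vertices in $\lk(v)$. Hence $v$ is adjacent to all other vertices. A bipartite graph with at least three vertices has at most one such $v$. The compression $H_{\cD}$ of $H$ to $\ell^2(\cD)$ is therefore a direct sum of zero blocks and, if $v$ exists, of blocks $\alpha_v\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$. Its spectrum is a finite set $\mathcal Z$.

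By \eqref{e:xi} and \eqref{e:D}, $\|(H_{\cD}-\lambda)P_{\cD}\xi_\eta\|_2\to0$, so $\|\operatorname{dist}(\lambda,\mathcal Z)\xi_\eta\|_2^2\to0$. The limit of this quantity is $\pi\tau(p\operatorname{dist}(H,\mathcal Z)^2)$. Thus $p\le\mathbf 1_{\mathcal Z}(H)$.

It remains to show that $q=\mathbf 1_{\{\lambda_0\}}(H)\in L\Gamma$ vanishes for every $\lambda_0\in I$. We have $F^q\to0$ in norm at each $\lambda\neq\lambda_0$, so $r(q)=0$. Hence \eqref{e:D} applies to $\sqrt\eta\,Gq=\sqrt\eta\,(\lambda_0-z)^{-1}q$. The coefficient of this vector at $1\in\Gamma$ has squared norm tending to $\pi\tau(q)^2$. Since $1\notin\cD$, we get $q=0$.
\end{proof}

\section{End of the proof}\label{s:end}

We now prove Theorem~\ref{t:comm}. Suppose that $p$ is conserved and $p\le\mathbf 1_\Delta(H)$ for a Borel set $\Delta$. Then $\tau(F(\lambda))$ is $\pi$ times the Poisson integral of a finite measure carried by $\Delta$, so it tends to zero for almost every $\lambda\notin\Delta$. Consequently
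\begin{equation}\label{e:loc}
p\le\mathbf 1_\Delta(H)\quad\Longrightarrow\quad e_v\le\mathbf 1_\Delta(\lambda).
\end{equation}
If $|\Delta|=0$, this gives $r(\mathbf 1_\Delta(H))=0$, and $\mathbf 1_\Delta(H)=0$ by Proposition~\ref{p:sing}.

Let $p$ be a conserved projection which is real or belongs to $L\Gamma$. By Proposition~\ref{p:flux}, $Q^p\sigma Q^{1-p}=0$, so $\supp(Q^p)\,\sigma\supp(Q^{1-p})=0$. By Proposition~\ref{p:full}, this means that
\[
|\Omega_p\cap\Omega_{1-p}|=0 .
\]
Put $\Delta=\Omega_p$, and consider the conserved projections
\[
p'=p\,\mathbf 1_{\R\setminus\Delta}(H),\qquad p''=(1-p)\,\mathbf 1_\Delta(H).
\]
Proposition~\ref{p:full} applies to both. The densities increase with the projection, so \eqref{e:loc} gives, up to null sets,
\[
\Omega_{p'}\subset\Omega_p\setminus\Delta,\qquad\Omega_{p''}\subset\Omega_{1-p}\cap\Delta .
\]
Thus $r(p')=r(p'')=0$, and $p'=p''=0$ by Proposition~\ref{p:sing}. In other words $p=\mathbf 1_\Delta(H)$. This proves Theorem~\ref{t:comm}, and with it Theorems~\ref{t:qe}, \ref{t:cor} and~\ref{t:masa}. \qed

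\appendix
\section{Boundary values in measure}\label{s:app}

The first proof adapts the classical argument for Kolmogorov's weak type estimate.

\begin{proof}[Proof of Lemma~\ref{l:bv}]
Write $A_\eta=A(\cdot+\ii\eta)\in\cM$ for $0<\eta\le1$. We first show that this family is bounded in measure. For $\varepsilon>0$, the function $U_\varepsilon=(1-\ii\varepsilon A)^{-1}$ is holomorphic with values in the contractions. In particular $\|1-U_\varepsilon\|_2^2\le2\Re\tau(1-U_\varepsilon)$. Poisson's formula for the bounded harmonic function on the right gives
\[
\int_\R\|1-U_\varepsilon(\lambda+\ii\eta)\|_2^2\,\frac{\dd\lambda}{\pi(1+\lambda^2)}\le2\Re\tau\big(1-U_\varepsilon(\ii+\ii\eta)\big)\le C\varepsilon ,
\]
with $C$ independent of $\eta$ and $\varepsilon$. So the projection $q=\mathbf 1_{[0,1/2]}(|1-U_\varepsilon|)\in\cM$ satisfies $\hat\tau(1-q)\le C'\varepsilon$. For $\zeta$ in the range of $q$,
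\[
\|\varepsilon A_\eta U_\varepsilon\zeta\|=\|(1-U_\varepsilon)\zeta\|\le\tfrac12\|\zeta\|\le\|U_\varepsilon\zeta\| .
\]
The range projection $q'$ of $U_\varepsilon q$ therefore has the same trace as $q$, and $\|A_\eta q'\|\le1/\varepsilon$. This is boundedness in measure.

The function $U_1$ is bounded and holomorphic with values in the separable Hilbert space $L^2(M)$. By Fatou's theorem and dominated convergence, $U_1(\cdot+\ii\eta)$ converges in $L^2(\cM)$. The identity
\[
\ii(A_\eta-A_{\eta'})=(1-\ii A_\eta)\big(U_1(\cdot+\ii\eta)-U_1(\cdot+\ii\eta')\big)(1-\ii A_{\eta'})
\]
shows that $(A_\eta)$ is Cauchy in measure, so it converges. If $\Im A$ is invertible, the same reasoning applies to $-A^{-1}$. Then $A^{-1}$ converges, and its limit is the inverse of the limit of $A$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:fatou}]
Let $q=1-\supp(y)\in\cM_J$, so that $qE_J(x_\eta)q\to0$. For $\varepsilon>0$, the projections $q_\eta=\mathbf 1_{[0,\varepsilon]}(qE_J(x_\eta)q)\in\cM_J$ tend to $1$. Hence $q_\eta qx_\eta qq_\eta\to qxq$, while
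\[
\hat\tau(q_\eta qx_\eta qq_\eta)=\hat\tau\big(q_\eta qE_J(x_\eta)qq_\eta\big)\le\varepsilon|I| .
\]
Fatou's lemma for traces \cite[Theorem 3.5]{FK} gives $\hat\tau(qxq)\le\varepsilon|I|$. As $\varepsilon$ is arbitrary, $qxq=0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{A} N. Anantharaman, \emph{Quantum ergodicity on regular graphs}, Comm. Math. Phys. \textbf{353} (2017).

\bibitem{AISW} N. Anantharaman, M. Ingremeau, M. Sabri and B. Winn, \emph{Quantum ergodicity for expanding quantum graphs in the regime of spectral delocalization}, J. Math. Pures Appl. \textbf{151} (2021).

\bibitem{ALM} N. Anantharaman and E. Le Masson, \emph{Quantum ergodicity on large regular graphs}, Duke Math. J. \textbf{164} (2015).

\bibitem{AS} N. Anantharaman and M. Sabri, \emph{Quantum ergodicity on graphs: from spectral to spatial delocalization}, Ann. of Math. \textbf{189} (2019).

\bibitem{Bel} S. Belinschi, \emph{Invariant projections for operators that are free over the diagonal}, arXiv:1811.03816.

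\bibitem{BBL} S. Belinschi, H. Bercovici and W. Liu, \emph{The atoms of the free additive convolution of two operator-valued distributions}, arXiv:1903.09002.

\bibitem{BH} Y. Benoist and P. de la Harpe, \emph{Adh\'erence de Zariski des groupes de Coxeter}, Compos. Math. \textbf{140} (2004).

\bibitem{BV} H. Bercovici and D. Voiculescu, \emph{Regularity questions for free convolution}, Oper. Theory Adv. Appl. \textbf{104} (1998).

\bibitem{Bia} P. Biane, \emph{Processes with free increments}, Math. Z. \textbf{227} (1998).

\bibitem{BR} F. Boca and F. R\u adulescu, \emph{Singularity of radial subalgebras in $\mathrm{II}_1$ factors associated with free products of groups}, J. Funct. Anal. \textbf{103} (1992).

\bibitem{Bor} C. Bordenave, \emph{Logarithmic regularity of spectral measures on infinite graphs}, arXiv:2606.03006.

\bibitem{BLS} C. Bordenave, C. Letrouit and M. Sabri, \emph{Quantum mixing on large Schreier graphs}, arXiv:2601.14182.

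\bibitem{CSW} M. Caspers, A. Skalski and M. Wasilewski, \emph{On MASAs in $q$-deformed von Neumann algebras}, arXiv:1704.02804.

\bibitem{CLST} M. Conder, A. Lubotzky, J. Schillewaert and F. Thilmany, \emph{Constructing highly regular expanders from hyperbolic Coxeter groups}, Trans. Amer. Math. Soc. \textbf{375} (2022).

\bibitem{DJ} M. Davis and T. Januszkiewicz, \emph{Right-angled Artin groups are commensurable with right-angled Coxeter groups}, J. Pure Appl. Algebra \textbf{153} (2000).

\bibitem{FK} T. Fack and H. Kosaki, \emph{Generalized $s$-numbers of $\tau$-measurable operators}, Pacific J. Math. \textbf{123} (1986).

\bibitem{Gr} E. R. Green, \emph{Graph products of groups}, Ph.D. thesis, University of Leeds, 1990.

\bibitem{JV} P. Julg and A. Valette, \emph{$K$-theoretic amenability for $\mathrm{SL}_2(\mathbb Q_p)$, and the action on the associated tree}, J. Funct. Anal. \textbf{58} (1984).

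\bibitem{McK} T. McKenzie, \emph{The necessity of conditions for graph quantum ergodicity and Cartesian products with an infinite graph}, C. R. Math. Acad. Sci. Paris \textbf{360} (2022).

\bibitem{MS} T. McKenzie and M. Sabri, \emph{Quantum ergodicity for periodic graphs}, Comm. Math. Phys. \textbf{403} (2023).

\bibitem{Nel} E. Nelson, \emph{Notes on non-commutative integration}, J. Funct. Anal. \textbf{15} (1974).

\bibitem{Pyt} T. Pytlik, \emph{Radial functions on free groups and a decomposition of the regular representation into irreducible components}, J. Reine Angew. Math. \textbf{326} (1981).

\bibitem{SGV} A. Salehi Golsefidy and P. Varj\'u, \emph{Expansion in perfect groups}, Geom. Funct. Anal. \textbf{22} (2012).

\bibitem{Voi} D. Voiculescu, \emph{The coalgebra of the free difference quotient and free probability}, Int. Math. Res. Not. (2000).

\bibitem{Zel} S. Zelditch, \emph{Quantum ergodicity of $C^*$ dynamical systems}, Comm. Math. Phys. \textbf{177} (1996).

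\end{thebibliography}

\end{document}
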